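# VARIANCE BOUNDING RANDOM WALKS IN DOUBLY STOCHASTIC ENVIRONMENTS

Claude

*Autonomous unpublished manuscript*

Kozma and Tóth asked whether a random walk in an ergodic doubly stochastic environment must satisfy a central limit theorem as soon as its mean square displacement grows at most linearly. We prove that it must. For elliptic walks the theorem holds in almost every environment. More precisely, a quenched central limit theorem holds if and only if the variance is linearly bounded in some stationary system of coordinates; otherwise the walk spreads faster than diffusively. For elliptic walks this property depends only on the antisymmetric part of the rates. It yields an invariance principle for centred elliptic walks in dimensions one and two, but not in dimensions five and higher.

**1. Introduction.** Random walks in doubly stochastic environments are the lattice model of diffusion in an incompressible random flow. Central limit theorems (CLTs) for such walks and diffusions have been obtained under integrability assumptions on a stream tensor for the flow (e.g., [4, 8, 9, 11]). Kozma and Tóth [10] proved a CLT, in probability with respect to the environment, under the $H_{-1}$ condition that this tensor is square integrable. Tóth obtained an almost sure CLT under a slightly higher moment [14], and recently weakened the ellipticity assumption while keeping an $H_{-1}$ condition [15]. The $H_{-1}$ condition implies $\mathbf E|X_t|^2\le Ct$, but is stronger than that bound. Kozma and Tóth ([10], Section 1.2) asked whether the bound alone implies a CLT. To our knowledge the question has remained open.

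Our terminology and the form of Theorems 2 and 4 follow Roberts and Rosenthal [13]. Building on [7], they showed that a reversible chain has CLTs for all $L^2$ functionals exactly when it is *variance bounding*, and that this property survives comparisons which finer properties do not. Our walks are not reversible and need have no spectral gap, but we show that the same principle governs them. We answer the question of [10] affirmatively, identify the form of variance bounding which is equivalent to the CLT, and prove a comparison theorem. We then use a lacunary sum, in the spirit of the proof of Theorem 7 of [13], to show that the conclusion cannot in general be strengthened to an invariance principle.

**2. Variance bounding walks.** Let $(\tau_x)_{x\in\mathbf Z^d}$ be an ergodic measure-preserving action on a probability space $(\Omega,\pi)$, and write $\pi(f)=\int f\,d\pi$. The letter $z$ always ranges over the $2d$ unit vectors of $\mathbf Z^d$. We are given rates $p_z:\Omega\to[0,\infty)$, with symmetric and antisymmetric parts
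$$s_z=\tfrac12(p_z+p_{-z}\circ\tau_z),\qquad a_z=\tfrac12(p_z-p_{-z}\circ\tau_z).$$
We assume throughout that
$$\sum_z a_z=0,\qquad \pi(p_z)<\infty,\qquad \pi(1/s_z)<\infty. \tag{1}$$
The first condition is double stochasticity. The walk is *elliptic* if the $p_z$ and $1/s_z$ are bounded, which is the setting of [10].

Under the quenched law $\mathbf P^x_\omega$, the walk $X_t$ starts at $x$ and jumps from $y$ to $y+z$ at rate $p_z(\tau_y\omega)$. Put $\mathbf P_\omega=\mathbf P^0_\omega$, and let $\mathbf P=\int\mathbf P_\omega\,\pi(d\omega)$ be the annealed law.

By (1), counting measure is subinvariant for the minimal walk. Hence the mean number of jumps by time $t$ is at most $t\sum_z\pi(p_z)$, there is no explosion, and $\omega_t=\tau_{X_t}\omega$ is stationary under $\mathbf P$. It is ergodic because $s_z>0$. In particular $\mathbf E X_t=vt$ and $X_t/t\to v$ almost surely, where $v=\sum_z z\,\pi(p_z)$.

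A *cocycle* is a scalar or vector function $\Phi(\omega,x)$, integrable in $\omega$, such that
$$\Phi(\omega,x+y)=\Phi(\omega,x)+\Phi(\tau_x\omega,y).$$
Write $\Phi_z=\Phi(\cdot,z)$. The *energy* of $\Phi$ is $\sum_z\pi(p_z|\Phi_z|^2)=\sum_z\pi(s_z|\Phi_z|^2)$. A *system of coordinates* is an $\mathbf R^d$-valued cocycle of finite energy with $\pi(\Phi(\cdot,x))=x$ for all $x$. It is thus a stationary deformation of the lattice with no average strain. The simplest example is $\Phi(\omega,x)=x$.

DEFINITION. The walk is *variance bounding* if there are a system of coordinates $\Phi$ and $C<\infty$ such that $\mathbf E|\Phi(\omega,X_t)-\mathbf E\Phi(\omega,X_t)|^2\le Ct$ for all $t\ge1$.

**3. Relation to central limit theorems.** Say that laws depending on $\omega$ converge *in $\pi$-probability* if their integrals against each bounded continuous function do. Our first result answers the question of [10]. All proofs are collected in Section 6.

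THEOREM 1. *Suppose that $\liminf_{t\to\infty}t^{-1}\mathbf E|X_t|^2<\infty$. Then there is a positive definite matrix $\Sigma$ such that the finite-dimensional distributions of $(N^{-1/2}X_{Nt})_{t\ge0}$ under $\mathbf P_\omega$ converge, in $\pi$-probability, to those of Brownian motion with covariance $\Sigma$. If the walk is elliptic, they converge for $\pi$-almost every $\omega$.*

No stream tensor is assumed to exist. Theorem 1 comes from an exact characterization, valid for any velocity $v$. Define the quenched concentration function
$$Q_t(K)=\sup_{y\in\mathbf R^d}\mathbf P_\omega(|X_t-y|\le K\sqrt t).$$

THEOREM 2. *The following are equivalent:*

(i) *The walk is variance bounding.*

(ii) *There are centrings $m_t(\omega)$ and a positive definite $\Sigma$ such that the law of $(X_t-m_t(\omega))/\sqrt t$ under $\mathbf P_\omega$ converges to $N(0,\Sigma)$ in $\pi$-probability.*

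(iii) *For some $K$, $\limsup_{t\to\infty}\pi(Q_t(K))>0$.*

*If these hold and $v=0$, then one may take $m_t=0$, and all the conclusions of Theorem 1 hold.*

COROLLARY 3. *If $v=0$, then either the conclusions of Theorem 1 hold, or $|X_t|/\sqrt t\to\infty$ in $\mathbf P$-probability.*

Thus a centred walk cannot have a non-Gaussian limit on the scale $\sqrt t$. Nor can it be diffusive along one sequence of times and superdiffusive in probability along another.

**4. Relation to changes of the rates.** For reversible chains, variance bounding is inherited along the Peskun order ([13], Theorem 8). For elliptic walks, the reversible part of the dynamics can be changed at will.

THEOREM 4. *Let $p$ and $\tilde p$ be elliptic doubly stochastic rates on the same $(\Omega,\pi,\tau)$, with $\tilde a_z=\kappa a_z$ for a constant $\kappa\ne0$. Then one walk is variance bounding if and only if the other is.*

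For example, an elliptic walk satisfies the CLT of Theorem 2 if and only if its time reversal does. Also, for the rates $1+\kappa a_z$, the CLT holds for all admissible $\kappa\neq0$ or for none. So the strength of the flow cannot produce a transition from diffusive to superdiffusive behaviour.

**5. Relation to invariance principles.** Whether Theorem 1 extends to convergence of paths depends on the dimension.

THEOREM 5. *Let $d\le2$, and let the walk be elliptic and variance bounding, with $v=0$. Then for $\pi$-almost every $\omega$, the process $N^{-1/2}X_{N\cdot}$ converges under $\mathbf P_\omega$ to Brownian motion in the Skorokhod topology.*

THEOREM 6. *For every $d\ge5$ there is an elliptic walk, with $s_z\equiv1$ and $\mathbf E|X_t|^2\le Ct$ for all $t$, such that the annealed laws of $N^{-1/2}X_{N\cdot}$ are not tight in the Skorokhod topology.*

The walk in Theorem 6 is occasionally carried a distance of order $\sqrt N$, and then back again, in time $o(N)$.

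**6. Harmonic coordinates and theorem proofs.** Let $B_n=[-n,n]^d\cap\mathbf Z^d$, let $\operatorname{av}_B$ denote the average over $B$, and let $\nabla_z$ denote the forward difference in direction $z$. We use two standard facts about elliptic walks. The first is Nash's bound (see [10, 14]),
$$\mathbf P_\omega(X_t=x)\le Ct^{-d/2}. \tag{2}$$
The second is Lemma 2.4 of [8]. For $f\in L^2(\pi)$, let $\|f\|_{-1}$ be the supremum of $\pi(fg)$ over $g\in L^2(\pi)$ with $\sum_z\pi((g\circ\tau_z-g)^2)\le1$. Then
$$\mathbf E\sup_{s\le t}\Big(\int_0^sf(\omega_r)\,dr\Big)^2\le Ct\,\|f\|_{-1}^2, \tag{3}$$
where $C$ depends only on the lower bound for $s_z$.

Call a cocycle *harmonic* if it has finite energy and its drift $\sum_zp_z\Phi_z$ is almost surely constant. Deriving CLTs from harmonic coordinates is classical (e.g., [1, 2, 9, 14]). It normally requires heat kernel or tightness estimates. The next lemma, an ergodic version of Hajłasz's pointwise inequality [5], lets us use stationarity instead.

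LEMMA 7. *Let $\chi$ be a cocycle with mean zero, and let $\varepsilon>0$. There is an almost surely finite $G:\Omega\to[0,\infty]$ such that, almost surely, for all $x,y$,*
$$|\chi(\omega,x)-\chi(\omega,y)|\le\varepsilon|x-y|+G(\tau_x\omega)+G(\tau_y\omega). \tag{4}$$

PROOF. We first recall why $\operatorname{av}_{B_n}|\chi(\omega,\cdot)|=o(n)$ almost surely (cf. [2]). The $\ell^1$ Poincaré inequality on dyadic cubes gives, for any $f$ on $\mathbf Z^d$,
$$\operatorname{av}_{B_n}|f-f(0)|\le C\sum_{2^k\le2n}2^k\operatorname{av}_{B_{2^k}}\sum_z|\nabla_zf|.$$
So by the ergodic theorem, every cocycle $\psi$ satisfies
$$\limsup_n n^{-1}\operatorname{av}_{B_n}|\psi|\le C\sum_z\pi(|\psi_z|).$$
Let $g_k=-\operatorname{av}_{B_k}\chi$, and take $\psi(\omega,x)=\chi(\omega,x)-g_k(\tau_x\omega)+g_k(\omega)$. Then $\psi_z=\operatorname{av}_{y\in B_k}\chi_z\circ\tau_y$, which tends to $0$ in $L^1$ as $k\to\infty$. For fixed $k$, the averages of $|g_k(\tau_x\omega)-g_k(\omega)|$ over $B_n$ stay bounded. The claim follows.

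Hence $G=\sup_{n\ge0}(2^d\operatorname{av}_{B_n}|\chi|-\varepsilon n/3)$ is finite. Given $x,y$, put $n=|x-y|_\infty$, and average the inequality
$$|\chi(x)-\chi(y)|\le|\chi(w)-\chi(x)|+|\chi(w)-\chi(y)|$$
over $w\in x+B_n\subseteq y+B_{2n}$. This gives (4). □

The main step is the following. Building harmonic cocycles from a normalized heat flow is familiar in group theory (e.g., [12]), and an alternative of a similar kind for deterministic flows appears in [3].

THEOREM 8. *If there is no harmonic system of coordinates, then $\pi(Q_T(K))\to0$ as $T\to\infty$, for every $K$.*

PROOF. A scalar cocycle has mean $b\cdot x$ for some vector $b$, its *slope*. The slopes of harmonic cocycles form a subspace of $\mathbf R^d$, which is proper by hypothesis. Fix a unit vector $e$ orthogonal to it.

*Step 1: energy bounds.* Let $m=\lceil K\sqrt T\rceil+1$ and $B=B_{2m}$. Define $F_t(x)=F_t(\omega,x)\in\ell^2(\mathbf Z^d)$ by
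$$F_t(x)(y)=|B|^{-1/2}\,\mathbf P^x_\omega(X_t\in y+B).$$
Norms and inner products in this proof are those of $\ell^2$, and differences $\nabla_z$ act on $x$. We have $\|F_t(x)\|\le1$. Replacing $\omega$ by $\tau_w\omega$ shifts both $x$ and $y$ by $w$, so inner products of these vectors are stationary. The backward equation reads
$$\partial_tF_t(x)=\sum_zp_z(\tau_x\omega)\nabla_zF_t(x).$$

Put $\Gamma_z=(\int_0^T\|\nabla_zF_t(0)\|^2dt)^{1/2}$. The process $F_{T-t}(X_t)$ is a bounded martingale. Computing its quadratic variation and using stationarity gives
$$\sum_z\pi(s_z\Gamma_z^2)=\sum_z\pi(p_z\Gamma_z^2)=1-\pi(\|F_T(0)\|^2)\le1. \tag{5}$$
The same identity at other times shows that $\pi(\|F_t(0)\|^2)$ is nonincreasing in $t$. Let $\Lambda=(\int_0^T\|\partial_tF_t(0)\|^2dt)^{1/2}\le\sum_zp_z\Gamma_z$. By (1), (5) and Cauchy–Schwarz,
$$\pi(\Gamma_z)+\pi(\Lambda)\le C. \tag{6}$$

*Step 2: a limiting cocycle.* Set
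$$k_T(w)=T^{-(d+1)/2}(e\cdot w)\exp(-|w|^2/4T),\qquad H_t(x)=\sum_wk_T(w)F_t(x+w).$$
Since $\sum|k_T|\le C$ and $\sum|\nabla_zk_T|\le CT^{-1/2}$, we have the deterministic bounds $\|H_t(x)\|\le C$ and $\|\nabla_zH_t(x)\|\le CT^{-1/2}$. Define
$$\alpha^T_z=T^{-1/2}\int_0^T\langle\nabla_zF_t(0),H_t(0)\rangle\,dt.$$
Then $|\alpha_z^T|\le C\Gamma_z$. By (5), any sequence $T\to\infty$ has a subsequence along which each $\alpha_z^T$ converges weakly in $L^2(s_z\pi)$ to some $\alpha_z$. By (1) and $p_z\le2s_z$, both $\alpha_z^T\to\alpha_z$ and $\sum_zp_z\alpha^T_z\to\sum_zp_z\alpha_z$ weakly in $L^1(\pi)$.

For fixed $x$,
$$\alpha_z^T\circ\tau_x=T^{-1/2}\int_0^T\langle\nabla_zF_t(x),H_t(x)\rangle\,dt.$$
Replacing $H_t(x)$ by $H_t(0)$ changes this by at most $C|x|T^{-1/2}\,\Gamma_z\circ\tau_x$, which tends to $0$ in $L^1$. After the replacement, the expression is an exact gradient in $x$. Hence the limits $\alpha_z\circ\tau_x$ sum to zero around every closed lattice path. They are therefore the increments of a cocycle of finite energy.

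*Step 3: the cocycle is harmonic.* Write $D^T=\sum_zp_z\alpha_z^T$. The backward equation and integration by parts in $t$ give
$$D^T\circ\tau_x=T^{-1/2}\int_0^T\langle\partial_tF_t(x),H_t(x)\rangle\,dt=O(T^{-1/2})-q(x),$$
where $q(x)=T^{-1/2}\int_0^T\langle F_t(x),\partial_tH_t(x)\rangle\,dt$. By the product rule and Cauchy–Schwarz,
$$|q(z)-q(0)|\le T^{-1/2}\,\Gamma_z\sum_w|k_T(w)|\,\Lambda\circ\tau_{w+z}+\sum_w|k_T(w-z)-k_T(w)|\,\Lambda\circ\tau_w.$$
By (6), both terms tend to $0$ in probability. The sequence $D^T$ converges weakly in $L^1$, so it is uniformly integrable. Hence $D^T\circ\tau_z-D^T\to0$ in $L^1$. Thus $\sum_zp_z\alpha_z$ is translation invariant, and so constant. The slope of the cocycle is consequently orthogonal to $e$.

*Step 4: the slope.* Let $\mu_t$ be the measure on $[-\pi,\pi)^d$ with Fourier coefficients
$$c_t(x)=\pi(\langle F_t(x),F_t(0)\rangle)=\int e^{ix\cdot\theta}\mu_t(d\theta).$$
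Let $\nu_T$ be the image of $T^{-1}\int_0^T\mu_t\,dt$ under $\theta\mapsto\xi=\sqrt T\theta$. Its mass is at most $1$, and
$$\pi(\alpha_z^T)=\int\sqrt T\,(e^{iz\cdot\xi/\sqrt T}-1)\sum_wk_T(w)e^{-iw\cdot\xi/\sqrt T}\;\nu_T(d\xi).$$
By Poisson summation, the integrand equals $c\,(z\cdot\xi)(e\cdot\xi)\exp(-|\xi|^2)+o(1)$, uniformly on the support of $\nu_T$, for a constant $c>0$. Step 3 applies to a subsequence of every sequence, so
$$\int(e\cdot\xi)^2\exp(-|\xi|^2)\,\nu_T(d\xi)\longrightarrow0. \tag{7}$$

*Step 5: the mass of $\nu_T$ vanishes.* We have $\sum_yF_t(0)(y)=|B|^{1/2}$, and $\sum_xF_t(x)(y)\le|B|^{1/2}$ by subinvariance of counting measure. Hence $c_t\ge0$ and $\sum_xc_t(x)\le|B|$. So $\nu_T$ has a density bounded by $|B|T^{-d/2}\le C$. Together with (7), this shows that $\nu_T$ gives vanishing mass to each compact set.

Next, use $\|F_t(x)-F_t(0)\|\le2$ and apply (6) along a path from $0$ to $x$:
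$$\int\big(1-\cos(x\cdot\xi/\sqrt T)\big)\,\nu_T(d\xi)\le\frac1T\int_0^T\pi(\|F_t(x)-F_t(0)\|)\,dt\le\frac{C|x|}{\sqrt T}.$$
Averaging over $x\in B_{\lfloor\delta\sqrt T\rfloor}$ gives $\nu_T(|\xi|>C'/\delta)\le C\delta$ for large $T$. Thus the total mass of $\nu_T$ tends to $0$. By monotonicity in $t$, this mass is at least $\pi(\|F_T(0)\|^2)$.

Finally, a ball of radius $K\sqrt T$ has all its lattice points in $y+B$ for at least $|B_m|\ge2^{-d}|B|$ values of $y$. So $Q_T(K)^2\le2^d\|F_T(0)\|^2$, and the theorem follows. □

We prove Theorem 2 before Theorem 1.

PROOF OF THEOREM 2. Let $X'$ be a second walk, independent of $X$ given $\omega$. Primes refer to this walk.

(i) $\Rightarrow$ (iii): Apply Lemma 7 to $\chi=\Phi-x$ with $\varepsilon=1/2$. This gives
$$|X_t-X'_t|\le2|\Phi(\omega,X_t)-\Phi(\omega,X_t')|+2G(\omega_t)+2G(\omega'_t).$$
Both $\omega_t$ and $\omega'_t$ have law $\pi$, so $(X_t-X'_t)/\sqrt t$ is tight. Since $\mathbf P(|X_t-X'_t|\le K\sqrt t)\le\pi(Q_t(K))$, (iii) follows.

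(ii) $\Rightarrow$ (iii): This is clear.

(iii) $\Rightarrow$ (i), (ii): Theorem 8 provides harmonic coordinates $\Phi$, with constant drift $v'$ say. Then $M_t=\Phi(\omega,X_t)-v't$ is a square integrable martingale with stationary increments. Its covariance is $t\Sigma$, where
$$\Sigma=\sum_z\pi(p_z\Phi_z\Phi_z^{\mathsf T}).$$
This proves (i). For every vector $b$ we have $|b\cdot z|^2=\pi(b\cdot\Phi_z)^2\le\pi(1/s_z)\,b^{\mathsf T}\Sigma b$, so $\Sigma$ is positive definite.

The ergodic theorem for $\omega_t$ verifies the bracket and Lindeberg conditions of the martingale invariance principle [6]. Hence, for almost every $\omega$, $N^{-1/2}M_{N\cdot}$ converges under $\mathbf P_\omega$ to Brownian motion with covariance $\Sigma$. Dividing (4) for $\chi=\Phi-x$ by $t$, at the points $X_t$ and $0$, shows that $v'=v$.

Put $R_t=X_t-M_t=vt-\chi(\omega,X_t)$. For $\varepsilon\le1/2$, Lemma 7 gives
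$$|R_t-R'_t|\le2\varepsilon|M_t-M'_t|+2G(\omega_t)+2G(\omega_t').$$
As $\varepsilon$ is arbitrary, $(R_t-R_t')/\sqrt t\to0$ in probability. Let $m_t(\omega)$ be the coordinatewise median of $R_t$ under $\mathbf P_\omega$. The weak symmetrization inequality gives $(R_t-m_t)/\sqrt t\to0$ in $\mathbf P$-probability. This proves (ii).

Now let $v=0$. Applying (4) at $X_t$ and $0$ gives
$$|X_t-M_t|\le2\varepsilon|M_t|+2G(\omega)+2G(\omega_t). \tag{8}$$
So $(X_t-M_t)/\sqrt t\to0$ in $\mathbf P$-probability, and the finite-dimensional distributions converge in $\pi$-probability.

Suppose also that the walk is elliptic. By (8), almost sure convergence follows if we show that, for each almost surely finite $G$,
$$\lim_{L\to\infty}\limsup_{t\to\infty}\mathbf P_\omega(G(\omega_t)>L)=0\quad\text{almost surely.} \tag{9}$$
The time averages of the probability in (9) converge to $\pi(G>L)$ by the ergodic theorem. Combining this with (8) for $\varepsilon=1/2$ and the invariance principle for $M$, we find constants $\delta(R)\to0$ as $R\to\infty$ such that, almost surely,
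$$\limsup_{t\to\infty}\frac2t\int_{t/2}^t\mathbf P_\omega(|X_s|>R\sqrt t)\,ds\le\delta(R).$$
Let $A=\{G>L\}$ and $g(\omega)=\sup_{u>0}u^{-1}\int_0^u\mathbf P_\omega(\omega_r\in A)\,dr$. The $L^2$ maximal ergodic inequality gives $\pi(g)\le2\pi(A)^{1/2}$. Apply the Markov property at time $s$, use (2), and average over $s\in[t/2,t]$:
$$\mathbf P_\omega(\omega_t\in A)\le\frac2t\int_{t/2}^t\mathbf P_\omega(|X_s|>R\sqrt t)\,ds+Ct^{-d/2}\sum_{|x|\le R\sqrt t}g(\tau_x\omega).$$
By the spatial ergodic theorem, the upper limit is at most $\delta(R)+CR^d\pi(A)^{1/2}$. Letting $L\to\infty$ and then $R\to\infty$ proves (9). □

PROOF OF THEOREM 1. Since $\mathbf E|X_t|^2\ge|v|^2t^2$, we have $v=0$. Chebyshev's inequality along a subsequence gives condition (iii) of Theorem 2. □

PROOF OF COROLLARY 3. If condition (iii) fails, then $\mathbf P(|X_t|\le K\sqrt t)\le\pi(Q_t(K))\to0$ for all $K$. Otherwise Theorem 2 applies. □

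PROOF OF THEOREM 4. Suppose the $p$-walk is variance bounding. By Theorems 2 and 8 it has harmonic coordinates $\Phi$. Their drift for the other walk is
$$\sum_z\tilde p_z\Phi_z=\kappa v+f,\qquad f=\sum_zc_z\Phi_z,\qquad c_z=\tilde s_z-\kappa s_z.$$
Here $c_z=c_{-z}\circ\tau_z$ is bounded, $\Phi_z\in L^2(\pi)$, and $\Phi_z=-\Phi_{-z}\circ\tau_z$. So
$$\pi(fg)=-\tfrac12\sum_z\pi\big(c_z\Phi_z\,(g\circ\tau_z-g)\big),$$
and each component of $f$ has finite $\|\cdot\|_{-1}$ norm. Now $\Phi(\omega,\tilde X_t)-\kappa vt$ is the sum of a martingale with linear variance and $\int_0^tf(\tilde\omega_r)\,dr$. By (3), the $\tilde p$-walk is variance bounding. The converse follows by symmetry. □

PROOF OF THEOREM 5. Take harmonic coordinates $\Phi$ and put $\chi=\Phi-x$. It suffices to show that $\max_{B_n}|\chi|=o(n)$ almost surely. Indeed, this gives $|X_t-M_t|\le\varepsilon|M_t|+C(\varepsilon,\omega)$ for all $t$. For $d=1$ the claim is Birkhoff's theorem. For $d=2$ we use the maximum principle, as in [1].

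Fix $\varepsilon\in(0,1)$, take $G$ from Lemma 7, and call $y$ *good* if $G(\tau_y\omega)\le L$. Choose $L$ so that good sites have density sufficiently close to $1$. By the ergodic theorem, the following holds for all large $n$ and all $x\in B_n$. The sum of $\sum_z|\nabla_z\Phi|$ over the square of radius $2\varepsilon n$ about $x$ is at most $C(\varepsilon n)^2$, and all but a small fixed fraction of that square is good.

Hence some square contour about $x$, of radius between $\varepsilon n$ and $2\varepsilon n$, contains a good site $y$ and carries an oscillation of $\Phi$ of at most $C\varepsilon n$. The walk from $x$ reaches this contour almost surely, by (2). Optional stopping then gives $|\Phi(x)-\Phi(y)|\le C\varepsilon n$. By (4),
$$|\chi(x)|\le|\chi(y)|+C\varepsilon n\le C\varepsilon n+G(\omega)+L.$$
Here $C$ does not depend on $\varepsilon$, so the claim follows. □

PROOF OF THEOREM 6. It is enough to treat $d=5$, since independent simple random walk coordinates can be appended. Write $x=(x_1,x_2,y)$ with $y\in\mathbf Z^3$, and $X=(X^1,X^2,Y)$.

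*Construction.* Let $K_1$ be a large integer, and set
$$K_{j+1}=K_j^{10},\qquad w_j=K_j^5,\qquad\ell_j=K_j^6,\qquad T_j=\ell_j^3/w_j=K_j^{13}.$$
Fix smooth compactly supported functions $\beta$ on $\mathbf R^3$ and $\gamma$ on $\mathbf R^4$. We require $\beta(y)=-|y|^2/3$ on $[-2,2]^3$, $0\le\gamma\le1$, and $\gamma=1$ on $[-1,1]^4$. Let $h_j$ and $u_j$ be the $\ell_j$-periodic extensions of
$$h_j(y)=\ell_j\,\beta(y/w_j),\qquad u_j(x_1,y)=\sqrt{T_j}\,\gamma\big((x_1,y)/w_j\big).$$
Let $\Delta$ be the lattice Laplacian, and let $Df=\frac12[f(x_1+1,y)-f(x_1-1,y)]$. Define
$$V_j=-\Delta h_j,\qquad W_j=\Delta u_j+V_jDu_j,\qquad V=\sum_jV_j,\qquad W=\sum_jW_j.$$

Let $\Omega$ be the inverse limit of the groups $(\mathbf Z/\ell_j\mathbf Z)^4$, with Haar measure. The group $\mathbf Z^5$ acts ergodically on it by adding $(x_1,y)$. We regard the functions above as functions on $\Omega$, and evaluate them along $\omega_t$. Counting supports gives, with $C$ independent of $j$ and $K_1$,
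$$\begin{gathered}
\|V_j\|_\infty\le CK_j^{-4},\qquad \|W_j\|_\infty\le CK_j^{-5/2},\qquad \|\nabla h_j\|_\infty+\|\nabla u_j\|_\infty\le CK_j^{3/2},\\
\|\nabla h_j\|_2+\|\nabla u_j\|_2\le CK_j^{-1/2},\qquad\|u_j\|_2\le CK_j^{9/2},\qquad\|W_j\|_2\le CK_j^{-9/2}.
\end{gathered}\tag{10}$$
In particular $|V|,|W|\le1$ when $K_1$ is large. Take
$$p_{\pm e_1}=1\pm V/2,\qquad p_{\pm e_2}=1\pm W/2,$$
and let all other rates equal $1$. Since $V$ does not depend on $x_1$ and $W$ does not depend on $x_2$, these rates are doubly stochastic with $s_z\equiv1$. The generator of $\omega_t$ is $\Delta+VD$.

*The variance bound.* The process $Y$ is a simple random walk. The drift of $X^1$ is $V$, and $\|V\|_{-1}\le C\sum_j\|\nabla h_j\|_2<\infty$. By (3), these coordinates have linearly bounded second moments.

For $X^2$, note that $(\Delta+VD)u_j=W_j+\sum_{i\ne j}V_iDu_j$. Sum by parts in $y$, and use that $D$ is antisymmetric and commutes with multiplication by functions of $y$. With $k$ running over the three $y$ directions, this gives
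$$\pi(g\,V_iDu_j)=\sum_k\pi\big(\nabla_kh_i\,[\nabla_kg\,(Du_j)\circ\tau_k-Dg\,\nabla_ku_j]\big).$$
By (10), it follows that $\|V_iDu_j\|_{-1}\le CK_{i\wedge j}^{3/2}K_{i\vee j}^{-1/2}$. Dynkin's formula, Doob's inequality and (3) now give
$$\int_0^tW_j(\omega_s)\,ds=u_j(\omega_t)-u_j(\omega_0)+\rho_j(t),\qquad\Big\|\sup_{s\le t}|\rho_j(s)|\Big\|_2\le\varepsilon_j\sqrt t. \tag{11}$$
Here $\bar\varepsilon=\sum_j\varepsilon_j$ is finite, and tends to $0$ as $K_1\to\infty$. Combining (11) with the trivial bound $t\|W_j\|_2$, we obtain
$$\Big\|\int_0^tW(\omega_s)\,ds\Big\|_2\le C\sum_j\min\big(tK_j^{-9/2},K_j^{9/2}\big)+\bar\varepsilon\sqrt t\le C\sqrt t,$$
because the sequence $K_j$ is lacunary. Finally, $X^2_t=N_t+\int_0^tW(\omega_s)\,ds$, where $N$ is a martingale with unit jumps and bracket $2t$. Thus $\mathbf E|X_t|^2\le Ct$.

*Failure of tightness.* Drop the index $j$ from $w,\ell,T$. Modulo $\ell$, the $y$-component of $\omega_t$ is a stationary simple random walk on a three-dimensional torus. Let $\sigma$ be the time at which it first enters the cube $\{|y|_\infty\le w/2\}$.

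Its expected occupation time of this cube during $[0,T]$ is at least $cw^3T/\ell^3=cw^2$. From any starting point, the expected occupation time is at most
$$\int_0^T\min\{1,Cw^3(t^{-3/2}+\ell^{-3})\}\,dt\le Cw^2.$$
The strong Markov property therefore gives $\mathbf P(\sigma\le T)\ge c$. Given the past at time $\sigma$, with probability bounded below, the $y$-component stays in $\{|y|_\infty\le w\}$ throughout $I=[\sigma,\sigma+w^2]$. There $V_j=2\ell/w^2$, so on this event $\int_IV_j\,ds=2\ell$.

The other contributions to the increment of $X^1$ over $I$ are $o(\ell)$ in probability:

- The martingale part is $O(w)$.
- By Dynkin's formula for $\sum_{i<j}h_i$, the scales $i<j$ contribute $O(\ell_{j-1}+K_{j-1}w)$ in conditional $L^2$ norm.
- The scales $i>j$ contribute $O(w^2K_{j+1}^{-4})$.

Hence there is $c_0>0$, independent of $K_1$, such that the following event has probability at least $c_0$ for all large $j$: we have $\sigma\le T$, and during $I$ the coordinate $X^1$ visits every residue modulo $\ell$ while $|y|_\infty\le w$. On this event, $u_j(\omega_t)$ takes both the values $\sqrt T$ and $0$ during $I$.

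Now use (11) for the scales $i\le j$. The functions $u_i$ with $i<j$ have a sum which is uniformly $o(\sqrt T)$. The scales $i>j$ contribute $O(TK_{j+1}^{-5/2})=o(1)$ up to time $2T$. The oscillation of $N$ over $I$ is $O(w)=o(\sqrt T)$ in probability. Also
$$\mathbf P\Big(\sum_i\sup_{s\le2T}|\rho_i(s)|>\sqrt T/8\Big)\le128\,\bar\varepsilon^{\,2},$$
which is below $c_0/2$ once $K_1$ is large.

So, with probability at least $c_0/3$ for all large $j$, the coordinate $X^2$ oscillates by at least $\sqrt{T_j}/2$ on a subinterval of $[0,2T_j]$ of length $w_j^2=o(T_j)$. The rescaled jumps tend to zero, so Skorokhod tightness would force the modulus of continuity to vanish. Tightness therefore fails. □

REMARK. We have not determined whether the invariance principle can fail when $d=3$ or $4$. We also leave open whether the almost sure part of Theorem 1 holds under (1) alone.

**7. Summary.** For a walk in an ergodic doubly stochastic environment, a linear bound on the mean square displacement implies a CLT, which answers the question of Kozma and Tóth. Once stationary changes of coordinates are allowed, a linear variance bound is necessary as well as sufficient for a quenched CLT, and a walk which fails it spreads faster than $\sqrt t$. Among elliptic walks, the property is determined by the flow up to a constant multiple. For centred elliptic walks it gives convergence of paths when $d\le2$, whereas for $d\ge5$ it can give convergence of finite-dimensional distributions only.
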